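\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\co{\colon\thinspace}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BO}{BO}
\DeclareMathOperator{\MTSO}{MTSO}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{A stable h-principle: moduli of Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 55R40; Secondary: 57K20, 55P35, 20F36}

\begin{document}

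\begin{abstract}
Auroux classified Lefschetz fibrations up to fiber sum with a universal
fibration. We determine the higher homology of their moduli spaces under the
same stabilization. Over any closed oriented base it is the homology of a space
of maps into an explicit simply connected space.

For fibers of large genus we deduce an analogue of the Mumford conjecture. The
stable rational cohomology is the tensor product of a free algebra on slant
products of Miller--Morita--Mumford classes with the cohomology of the space of
configurations of critical values labeled by their vanishing cycles.
\end{abstract}
\maketitle

\section{Introduction}

A smooth map $f\co X\to S$ from a closed oriented $4$-manifold onto a closed
oriented surface is a \emph{Lefschetz fibration} if its critical points lie in
distinct fibers and are modeled on $(z_1,z_2)\mapsto z_1z_2$ in oriented charts.
When the fibers have genus $g\ge2$, the fibration is determined by its
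monodromy, a homomorphism from the fundamental group of the set of regular
values to the mapping class group $\Gamma_g$, see \cite{Ma}. The classification
of monodromies is out of reach, but it becomes simple after stabilization.
Auroux \cite{Au} proved that Lefschetz fibrations over $S^2$ with a section are
classified by a few numerical invariants, once we allow repeated fiber sums with
one universal fibration. This was extended to other bases in \cite{EHKT}.

These theorems describe the path components of a moduli space. Let us assume
that all singular fibers are irreducible, i.e., that all vanishing cycles are
nonseparating. Trivialize $f$ over a small disc and let $S^\circ$ be the
complement of its interior. If $f$ has $n$ critical values, then the braid group
on $n$ strands of $S^\circ$ acts on the set of monodromies. Let $\Br(f)$ be the
stabilizer of the monodromy of $f$, the group of \emph{liftable braids}. The
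component of $f$ in the moduli space is a classifying space of $\Br(f)$, see
\S\ref{s:data}.

We call a fibration $u$ over $S^2$ \emph{universal} if its singular fibers are
irreducible and its monodromy is onto $\Gamma_g$. Fiber sum with $u$ gives
homomorphisms
\[
\Br(f)\longrightarrow\Br(f\#u)\longrightarrow\Br(f\#2u)\longrightarrow\cdots .
\]

\begin{problem}
Determine the stable homology $\colim_k H_*(\Br(f\#ku))$, that is, the stable
characteristic classes of families of Lefschetz fibrations.
\end{problem}

For surface bundles the corresponding problem is the Mumford conjecture, proved
by Madsen and Weiss \cite{MW}. For Lefschetz fibrations we know of no earlier
computation in positive degrees.

There are two sources of classes. The first is the Miller--Morita--Mumford
classes $\kappa_i$, which can be integrated over cycles in the base. The second
is the configuration of critical values. Each critical value carries a circle,
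its vanishing cycle, and so has a label in $B\Diff(S^1)\simeq\BO(2)$. Let
$C_\infty(S^\circ;\BO(2))$ be the homotopy colimit, over $n$, of the spaces of
unordered configurations of $n$ points in $S^\circ$ with labels in $\BO(2)$. We
show that these two sources give all stable classes, and that there are no
relations between them.

\begin{theorem}\label{th:main}
Let $f$ be a Lefschetz fibration of genus $g\ge8$ with irreducible fibers over a
closed oriented surface $S$ of genus $h\ge0$, and let $u$ be universal. In
degrees $*\le(2g-13)/3$ there is an isomorphism of rings
\[
\lim_k H^*(\Br(f\#ku);\Q)\ \cong\
\Lambda\otimes H^*\bigl(C_\infty(S^\circ;\BO(2));\Q\bigr).
\]
Here $\Lambda$ is the free graded commutative algebra on the classes
\[
\kappa_i/\gamma_j\ \text{ of degree }2i-1\quad(i\ge1),\qquad
\kappa_i/[S]\ \text{ of degree }2i-2\quad(i\ge2),
\]
where $\gamma_1,\dots,\gamma_{2h}$ is a basis of $H_1(S)$.
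\end{theorem}

For example, for $S=S^2$ and $g\ge16$ the stable Betti numbers in degrees
$0,\dots,6$ are $1,1,1,1,3,4,6$, see Example~\ref{ex:betti}.

Theorem~\ref{th:main} comes from an integral statement that holds in every
genus. Let $K=B\Gamma_g$, and let $L$ be the component of the free loop space of
$K$ that corresponds to right-handed nonseparating Dehn twists. Put
\[
A=K\cup_{\mathrm{ev}}(D^2\times L),\qquad
\mathrm{ev}\co S^1\times L\to K,\quad \mathrm{ev}(\theta,\ell)=\ell(\theta).
\]
The space $A$ is simply connected. We regard a based map $S\to A$ as a
\emph{formal} Lefschetz fibration. All components of $\Map_*(S,A)$ are homotopy
equivalent, and $\Map^0_*(S,A)$ denotes the component of the constant map.

\begin{theorem}\label{th:hp}
For every $g\ge2$, every genus $g$ Lefschetz fibration $f$ over $S$ with
irreducible fibers, and every universal $u$, there is an isomorphism
\[
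\colim_k H_*(\Br(f\#ku);\Z)\ \cong\ H_*(\Map^0_*(S,A);\Z).
\]
\end{theorem}

\begin{theorem}\label{th:fib}
Let $g\ge4$ and $r=\lfloor(2g-4)/3\rfloor$. There is a homotopy fiber sequence
of simply connected spaces
\[
\Theta\longrightarrow A\longrightarrow \Sigma^2\BO(2)_+
\]
such that $K\to A$ lifts to a map $K\to\Theta$ which is an integral homology
isomorphism in degrees $\le r$. In these degrees $\Theta$ therefore has the
homology of $\Omega_0^\infty\MTSO(2)$.
\end{theorem}

\begin{remark}
The theorems concern the limit $k\to\infty$. We do not prove that the groups
$H_i(\Br(f\#ku))$ are eventually constant in $k$. There is, however, a
consequence at a finite stage. The limit in Theorem~\ref{th:main} is finite
dimensional in each degree of the stated range, so it injects into
$H^*(\Br(f\#ku);\Q)$ in this range for all sufficiently large $k$.
\end{remark}

We define the moduli spaces in \S\ref{s:data} and study fiber sums in
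\S\ref{s:sum}. In \S\ref{s:formal} we identify $A$ as the space of germs and
obtain an h-principle over surfaces with an open end. In \S\ref{s:stable} the end
is removed at the cost of stabilization, which proves Theorem~\ref{th:hp}.
Theorem~\ref{th:fib} is deduced from Harer stability in \S\ref{s:harer}, and
Theorem~\ref{th:main} is proved in \S\ref{s:proof}.

The method of \S\ref{s:formal}--\ref{s:stable} is the scanning and group
completion method of Segal and McDuff \cite{Mc,MS}. For Hurwitz spaces of finite
groups, a pushout of the form $A$ was introduced by Ellenberg, Venkatesh and
Westerland in the preprint \cite{EVW2}. That preprint was later withdrawn, and we
use no result from it. Closely related deloopings are in \cite{RW2,Bi}, and
homological stability for finite groups is studied in \cite{EVW,LL}. The argument
of Lemma~\ref{l:divide} is in the tradition of Conway--Parker \cite{FV} and
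Auroux \cite{Au}. The homology of the stabilizer of a curve is handled as in
B\"odigheimer--Tillmann \cite{BT}; compare also the work of Ebert and
Giansiracusa on stable curves \cite{EG}. What is new here is the stable homology
of Lefschetz fibrations over an arbitrary base, and its computation in
Theorems~\ref{th:main} and~\ref{th:fib}.

\section{Monodromy data}\label{s:data}

Until the end of \S\ref{s:stable} we work with an arbitrary discrete group $G$
and a conjugation invariant subset $c\subset G$. Let $K$ be a based $K(G,1)$, let
$L$ be the space of free loops in $K$ whose classes lie in $c$, and define $A$ as
in the introduction. By the van Kampen theorem, $A$ is simply connected if $c$
generates $G$.

\begin{definition}
Let $U$ be an oriented surface and $Z$ a compact polyhedron. A \emph{family of
monodromy data} on $U$ over $Z$ is a pair $(P,\varphi)$ of the following kind.
\begin{itemize}
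\item $P\subset Z\times U$ is closed, and the projection $P\to Z$ is a local
homeomorphism.
\item $\varphi\co(Z\times U)\setminus P\to K$ is continuous. For each $z\in Z$
it takes small positive loops around the points of $P_z$ to loops in $L$.
\end{itemize}
The family is \emph{trivial} on an open set if $P$ misses that set and $\varphi$
sends it to the base point.
\end{definition}

These families define a quasi-topological space $\Phi(U)$ in the sense of
\cite{Gr}; equivalently, one may use the simplicial set of families over
simplices. A subspace is \emph{open} if its preimage in every parameter space is
open. Note that points of $P$ are allowed to escape through the ends of $U$. If
$U$ has boundary, then $\Phi_\partial(U)$ denotes the space of families that are
trivial near $Z\times\partial U$.

The space $\Phi_\partial(S^\circ)$ fibers over the space of finite subsets $P$ of
the interior of $S^\circ$. The fiber is homotopy discrete. Its components are the
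homomorphisms $\pi_1(S^\circ\setminus P)\to G$ that send meridians into $c$ and
the boundary loop to $1$. The configuration spaces of $S^\circ$ are aspherical.
Hence each component of $\Phi_\partial(S^\circ)$ is aspherical, and its
fundamental group is the stabilizer of a homomorphism in a braid group of
$S^\circ$.

\begin{example}\label{ex:LF}
Let $G=\Gamma_g$, and let $c$ be the conjugacy class of right-handed
nonseparating Dehn twists. We call $\Phi_\partial(S^\circ)$ the \emph{moduli
space} of Lefschetz fibrations over $S$ with irreducible fibers, trivialized over
a disc. The component of $f$ is a classifying space of $\Br(f)$.
\end{example}

\section{Fiber sums}\label{s:sum}

Let $\mathcal H$ be the monoid, under concatenation, of finite tuples of elements
of $c$ modulo the Hurwitz moves $(t,t')\mapsto(tt't^{-1},t)$ on adjacent entries.
Write $|v|\in G$ for the product of the entries of $v$. Moving one block across
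another gives the relations
\begin{equation}\label{eq:braid}
v\cdot w=\bigl(|v|\,w\,|v|^{-1}\bigr)\cdot v=w\cdot\bigl(|w|^{-1}v\,|w|\bigr),
\end{equation}
where conjugation is applied to every entry.

\begin{definition}
A tuple $u$ is \emph{universal} if $|u|=1$ and its entries generate $G$ and meet
every conjugacy class in $c$.
\end{definition}

\begin{example}
In the setting of Example~\ref{ex:LF}, universal tuples are the monodromies of
universal fibrations. They exist for all $g\ge2$. Indeed, the twists about a chain
of $2g$ curves satisfy $(T_1\cdots T_{2g})^{4g+2}=1$, and $\Gamma_g$ is generated
by finitely many elements of $c$. Concatenate enough conjugates of this relator
for each generator to appear.
\end{example}

From now on we fix a universal tuple $u$. In particular, $c$ generates $G$.

\begin{lemma}\label{l:divide}
For every $w\in\mathcal H$ of length $n$ there is $w'\in\mathcal H$ with
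$w\cdot w'=w'\cdot w=u^n$.
\end{lemma}

\begin{proof}
By \eqref{eq:braid}, the element $u$ is central. Write $u=u_1\cdot v$, where $u_1$
is the first entry, so that $|v|=u_1^{-1}$. The second equality in
\eqref{eq:braid} gives $u=v\cdot u_1$. Thus the class of a tuple with product $1$
is invariant under cyclic permutations. The first equality now gives
\[
u=(u_1vu_1^{-1})\cdot u_1=u_1(v\cdot u_1)u_1^{-1}=u_1uu_1^{-1}.
\]
By cyclic symmetry $u$ is invariant under conjugation by each of its entries, and
hence by all of $G$.

Every $t\in c$ is an entry of a conjugate of $u$. Therefore
$u=t\cdot v_t=v_t\cdot t$ for some $v_t\in\mathcal H$. For $w=(t_1,\dots,t_n)$ take
$w'=v_{t_n}\cdots v_{t_1}$ and use that $u$ is central.
\end{proof}

Represent $u$ by a point of $\Phi_\partial([0,1]^2)$. Attaching this square to
$S^\circ$ along a boundary interval, and identifying the union with $S^\circ$,
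defines the \emph{stabilization map}
$s\co\Phi_\partial(S^\circ)\to\Phi_\partial(S^\circ)$. For Lefschetz fibrations it
is the fiber sum with $u$.

\section{Formal fibrations}\label{s:formal}

\begin{lemma}\label{l:germ}
The space $\Phi(\R^2)$ is weakly equivalent to $A$.
\end{lemma}

\begin{proof}
Cover $\Phi(\R^2)$ by two open subspaces. In $O_0$ the set $P$ misses the origin.
In $O_1$ it has a unique point $p$ nearest to the origin.

A compact family in $O_0$ has no points of $P$ in some disc about the origin. Pull
it back along an isotopy of embeddings that shrinks $\R^2$ into this disc and
fixes the origin. This shows that evaluation of $\varphi$ at the origin is a weak
equivalence $O_0\to K$.

For a compact family in $O_1$ choose a continuous radius which is larger than
$|p|$ and smaller than the norms of the other points. Shrink $\R^2$ into the disc
of that radius, keeping the disc of radius $|p|$ fixed. This deforms the family
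into the subspace where $P=\{p\}$, which is equivalent to $\R^2\times L$.

The same deformation gives $O_0\cap O_1\simeq(\R^2\setminus0)\times L$. The
inclusion into $O_1$ is the projection to $L$. The inclusion into $O_0$ evaluates
the loop in the direction of the origin, as seen from $p$. Hence $\Phi(\R^2)$ is
the homotopy pushout of $K\xleftarrow{\ \mathrm{ev}\ }S^1\times L\to L$.
\end{proof}

Recall that a sheaf of quasi-topological spaces is \emph{microflexible} if it has
the following property. Given compact sets $C'\subset C$ and a family of sections
near $C$, every deformation of its restriction near $C'$ extends near $C$ for a
short time.

\begin{lemma}
The sheaf $\Phi$ is microflexible, and orientation preserving diffeomorphisms act
on it.
\end{lemma}

\begin{proof}
The second assertion is clear. For the first, let $(P_{z,t},\varphi_{z,t})$ be a
deformation defined near $C'$. Over a compact neighborhood of $C'$ the points of
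$P_{z,0}$ are uniformly separated and move little in a short time. Using bump
functions, we find for small $t$ a continuous family of compactly supported
diffeomorphisms $\psi_{z,t}$, with $\psi_{z,0}=\mathrm{id}$, that carry $P_{z,0}$
to $P_{z,t}$ near $C'$.

After pulling back by $\psi_{z,t}$, the set $P$ does not depend on $t$ on a
neighborhood $N$ of $C'$. Choose a function $\chi$ with values in $[0,1]$,
supported in $N$ and equal to $1$ near $C'$. Replace $\varphi_{z,t}(x)$ by
$\varphi_{z,\chi(x)t}(x)$. The result extends by the initial family outside $N$.
Now push it forward by $\psi_{z,t}$.
\end{proof}

Taking germs at all points maps $\Phi$ to its sheaf of formal sections. On a
parallelized surface $U$, Lemma~\ref{l:germ} identifies the space of formal
sections with $\Map(U,A)$ up to weak equivalence. We obtain the \emph{scanning
map}
\[
\sigma\co\Phi_\partial(U)\longrightarrow\Map_\partial(U,A),
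\]
where the maps on the right send $\partial U$ to the base point. It is compatible
with restrictions.

We use Gromov's theorem \cite[\S2.2.1--2.2.2]{Gr}: on a polyhedron of positive
codimension, a microflexible sheaf invariant under diffeomorphisms is flexible,
and its map to the sheaf of formal sections is a weak equivalence. Flexibility
means that restriction maps are Serre fibrations. So, taking fibers, the space of
germs along an arc that are trivial near its endpoints is mapped by a weak
equivalence to $\Omega A$.

Choose a closed interval $I\subset\partial S^\circ$ disjoint from the interval
used for stabilization. Put
\[
W=S^\circ\cup_I\bigl(I\times[0,\infty)\bigr),\qquad E=I\times(0,\infty)\subset W,
\]
with corners smoothed, and parallelize $W$.

\begin{proposition}\label{p:open}
The scanning maps for $W$ and for $E$ are weak equivalences. Consequently, the
homotopy fiber of the restriction
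$\rho\co\Phi_\partial(W)\to\Phi_\partial(E)$ is weakly equivalent to
$\Map_*(S,A)$.
\end{proposition}

\begin{proof}
There are $2h$ disjoint compact arcs in $W$, with endpoints on $\partial W$, that
cut $W$ into a half-plane. An isotopy of embeddings, fixed near $\partial W$,
compresses $W$ into any given neighborhood of the union of $\partial W$ and these
arcs. Hence $\Phi_\partial(W)$ is weakly equivalent to the product, over the arcs,
of the spaces of germs trivial near the endpoints. Likewise
$\Map_\partial(W,A)\simeq(\Omega A)^{2h}$. Gromov's theorem applies to each factor.
For $E$ use the single arc $I\times\{1\}$.

The homotopy fiber of $\rho$ is therefore that of the restriction map from
$\Map_\partial(W,A)$ to $\Map_\partial(I\times\{1\},A)$. It is equivalent to
$\Map_\partial(S^\circ,A)=\Map_*(S,A)$.
\end{proof}

\section{The stable h-principle}\label{s:stable}

We need the following form of the group completion theorem
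\cite[Proposition~4]{MS}, see also \cite[\S6]{ERW}.

\begin{theorem}[McDuff--Segal]\label{th:MS}
Let $X_\bullet\to Y_\bullet$ be a map of semi-simplicial spaces. Suppose that all
face maps induce integral homology isomorphisms between the homotopy fibers of the
maps $X_p\to Y_p$. Then the map from each homotopy fiber of $X_0\to Y_0$ to the
corresponding homotopy fiber of $\|X_\bullet\|\to\|Y_\bullet\|$ is an integral
homology isomorphism.
\end{theorem}

For $t>0$ let $W_t\subset W$ be the compact surface bounded by the \emph{cut}
$I\times\{t\}$. Let $x\co I\to K$ be a loop that is trivial near its ends. Let
$M(x)$ be the space of monodromy data on $W_t$ such that $P$ misses the cut,
$\varphi$ restricts to $x$ on the cut, and the data are trivial near the rest of
the boundary. We identify the surfaces $W_t$ for different $t$ by stretching the
strip. For the constant loop we have $M(*)\simeq\Phi_\partial(S^\circ)$. The map
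$s$ acts on $M(x)$, and $M_\infty(x)$ denotes its mapping telescope.

Monodromy data $\xi$ on a rectangle $I\times[t,t']$, trivial near its two sides and
equal to $x$ and $y$ on its two cuts, define a gluing map $M(x)\to M(y)$. This map
commutes with $s$.

\begin{lemma}\label{l:invert}
Every gluing map induces an isomorphism $H_*(M_\infty(x))\to H_*(M_\infty(y))$.
\end{lemma}

\begin{proof}
Measure monodromy from one side of the rectangle. For fixed $x$ and $y$, the data
$\xi$ are then classified, up to deformation relative to the boundary, by elements
$w\in\mathcal H$ whose product is the difference of the classes of $y$ and $x$.
Stacking rectangles corresponds to multiplication in $\mathcal H$.

The element $u$ defines a gluing map $M(x)\to M(x)$ for every $x$. It is
represented by inserting the square that carries $u$ next to the chosen side. We
can slide this square along $\partial W$, near which all data are trivial, to the
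place where $s$ inserts it. So this gluing map is homotopic to $s$, and it is
invertible on $H_*(M_\infty(x))=\colim H_*(M(x))$.

By Lemma~\ref{l:divide}, there is a gluing map $M(y)\to M(x)$ whose composites with
the given one, in both orders, are homotopic to gluing maps of $u^n$. Both
composites are thus invertible on the homology of the telescopes.
\end{proof}

\begin{theorem}\label{th:general}
For every group $G$ and conjugation invariant subset $c$ with a universal tuple
$u$, scanning induces an integral homology isomorphism from the mapping telescope
of $s\co\Phi_\partial(S^\circ)\to\Phi_\partial(S^\circ)$ to $\Map_*(S,A)$.
\end{theorem}

\begin{proof}
For $t>0$ let $O_t\subset\Phi_\partial(E)$ be the subspace where $P$ misses the cut
$I\times\{t\}$. It is open because the cut is compact. These subspaces cover
$\Phi_\partial(E)$ because each $P$ is countable. Form the resolution of this cover
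and of its preimage:
\[
Y_p=\coprod_{t_0<\dots<t_p}O_{t_0}\cap\dots\cap O_{t_p},\qquad
X_p=\coprod_{t_0<\dots<t_p}\rho^{-1}(O_{t_0}\cap\dots\cap O_{t_p}).
\]
Then $\|Y_\bullet\|\simeq\Phi_\partial(E)$ and
$\|X_\bullet\|\simeq\Phi_\partial(W)$.

Let us find the homotopy fibers of $X_p\to Y_p$. On a summand of either space,
consider the restriction to $I\times[t_0,\infty)$. Both restriction maps are Serre
fibrations. Indeed, in a compact family $P$ misses a collar of the cut, so a
homotopy of the loop on the cut can be absorbed in that collar.

Let $x$ be the loop on the cut $t_0$. For $X_p$ the fiber of the restriction is
$M(x)$. For $Y_p$ it consists of data on $I\times(0,t_0]$ equal to $x$ on the cut.
This space is weakly contractible: stretch a collar of the cut over the whole strip,
pushing $P$ out through the open end, and then deform $\varphi$ to the map that
equals $x$ on every cut. Hence the homotopy fiber of $X_p\to Y_p$ is $M(x)$. The
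face maps $d_i$ with $i>0$ induce equivalences of homotopy fibers, while $d_0$
induces the gluing map of the rectangle between $t_0$ and $t_1$.

The map $s$ is supported away from $E$, so it acts on $X_\bullet$ over
$Y_\bullet$. Replace $X_\bullet$ by its telescope. The homotopy fibers become
$M_\infty(x)$, and by Lemma~\ref{l:invert} we may apply Theorem~\ref{th:MS}. It shows
that $M_\infty(*)$ has the homology of the homotopy fiber of the map from the
telescope of $\Phi_\partial(W)$ to $\Phi_\partial(E)$.

On $\Phi_\partial(W)$ the map $s$ is homotopic to the identity, since the square
carrying $u$ can be slid along $\partial W$ to infinity. So the inclusion of
$\Phi_\partial(W)$ in its telescope is a weak equivalence over $\Phi_\partial(E)$.
The theorem now follows from Proposition~\ref{p:open}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hp}]
Apply Theorem~\ref{th:general} to Example~\ref{ex:LF}. The component of the
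telescope that contains $f$ has homology $\colim_kH_*(\Br(f\#ku))$. It therefore
has the homology of a component of $\Map_*(S,A)$. Since $A$ is simply connected,
the group $\pi_2(A)$ acts transitively on these components by pinching off a
sphere, so they are all homotopy equivalent.
\end{proof}

\section{Vanishing cycles and Harer stability}\label{s:harer}

We return to $G=\Gamma_g$ and put $r=\lfloor(2g-4)/3\rfloor$. Let $\Gamma_{g,b}$ be
the mapping class group of a surface of genus $g$ with $b$ boundary circles, fixed
pointwise. We use two theorems.
\begin{itemize}
\item Harer stability \cite{Ha}, with the range of \cite{Bo,RW1}. The homomorphism
$\Gamma_{g-1,2}\to\Gamma_g$ obtained by gluing the two boundary circles is an
integral homology isomorphism in degrees $\le r$. (It is the composite of attaching
a pair of pants and attaching a disc.)
\item The Madsen--Weiss theorem \cite{MW}, with the same stability results. The map
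$B\Gamma_g\to\Omega_0^\infty\MTSO(2)$ is an integral homology isomorphism in degrees
$\le r$. In these degrees $H^*(\Gamma_g;\Q)=\Q[\kappa_1,\kappa_2,\dots]$ with
$\deg\kappa_i=2i$.
\end{itemize}
We call a map \emph{$k$-acyclic} if the reduced homology of its mapping cone
vanishes in degrees $\le k$.

\begin{lemma}\label{l:L}
There is a homotopy fiber sequence $Q\to L\to\BO(2)$ in which
$Q=B\Gamma_{g-1,2}$. The composite of $Q\to L$ with evaluation $L\to K$ is the
gluing map.
\end{lemma}

\begin{proof}
Let $\alpha$ be a nonseparating curve on the closed surface $F$ of genus $g$. The
space $L$ is a classifying space of the centralizer of the twist $T_\alpha$, and
evaluation corresponds to the inclusion of this centralizer in $\Gamma_g$. The
centralizer is the stabilizer of the isotopy class of $\alpha$.

The identity component of $\Diff^+(F)$ is contractible \cite{EE}, and so is the space
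of unparametrized curves isotopic to $\alpha$ \cite{Gra}. Hence
$L\simeq B\Diff^+(F,\alpha)$, where $\Diff^+(F,\alpha)$ is the group of
diffeomorphisms that preserve $\alpha$ as a set.

The restriction $\Diff^+(F,\alpha)\to\Diff(\alpha)\simeq\mathrm O(2)$ is a fibration.
It is surjective because some diffeomorphism reverses $\alpha$ and exchanges its
sides. Its kernel is homotopy equivalent to the group of diffeomorphisms, relative
to the boundary, of $F$ cut along $\alpha$, and so to $\Gamma_{g-1,2}$. Pass to
classifying spaces.
\end{proof}

Put $B=\Sigma^2\BO(2)_+=(D^2\times\BO(2))/(S^1\times\BO(2))$. Collapsing $K$ to a
point and applying $L\to\BO(2)$ defines a map
\[
q\co A\longrightarrow B .
\]

\begin{proof}[Proof of Theorem~\ref{th:fib}]
Replace $q$ by a fibration $\widetilde A\to B$, with fiber $\Theta$ over the base
point. Since $q$ collapses $K$, we have a map of pairs
$(A,K)\to(\widetilde A,\Theta)$. We prove by induction that $K\to\Theta$ is
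$k$-acyclic for all $k\le r+1$. The case $k=0$ holds because $A$ is connected and
$B$ is simply connected.

Pull the fibration back along $D^2\times\BO(2)\to B$, and let $\widetilde L$ be its
restriction to $\{0\}\times\BO(2)$. By excision,
\[
H_*(A,K)\cong H_{*-2}(L),\qquad
H_*(\widetilde A,\Theta)\cong H_{*-2}(\widetilde L).
\]
Under these isomorphisms the map of pairs is induced by a map $L\to\widetilde L$
over $\BO(2)$. On fibers this is a map $Q\to\Theta$. Moving along a radius of $D^2$
identifies it with the composite $Q\to K\to\Theta$.

Suppose that $K\to\Theta$ is $k$-acyclic, with $k\le r$. By Lemma~\ref{l:L} and Harer
stability, $Q\to\Theta$ is $k$-acyclic. The relative Serre spectral sequence shows
that $L\to\widetilde L$ is $k$-acyclic. Hence the mapping cone of
$C_*(A,K)\to C_*(\widetilde A,\Theta)$ has no homology in degrees $\le k+2$. As
$A\to\widetilde A$ is a homotopy equivalence, this cone is equivalent to the
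suspension of the cone of $C_*(K)\to C_*(\Theta)$. So $K\to\Theta$ is
$(k+1)$-acyclic, which completes the induction.

In particular $K\to\Theta$ is a homology isomorphism in degrees $\le r$. Since $A$
is simply connected, $\pi_1(\Theta)$ is a quotient of $\pi_2(B)$ and hence abelian.
For $g\ge4$ we have $r\ge1$, so $\pi_1(\Theta)=H_1(\Gamma_g)=0$. The last assertion
of the theorem is the Madsen--Weiss theorem.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{l:L} and Harer stability, the map $L\to K\times\BO(2)$ is $r$-acyclic
on fibers over $\BO(2)$, and hence is $r$-acyclic. The ring $H^*(\BO(2);\Q)$ is
polynomial on a class of degree $4$. So $H^*(L;\Q)$ vanishes in odd degrees less
than $r$. For $2i\le r$ the exact sequence
\[
H^{2i}(A;\Q)\longrightarrow H^{2i}(K;\Q)\longrightarrow
H^{2i+1}(A,K;\Q)=H^{2i-1}(L;\Q)=0
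\]
shows that $\kappa_i$ extends to $A$. Choose extensions, still denoted by
$\kappa_i$. They define a map
\[
(\kappa,q)\co A\longrightarrow\Pi\times B,\qquad \Pi=\prod_{2i\le r}K(\Q,2i).
\]

This is a map over $B$, and on fibers it is a map $\Theta\to\Pi$. By
Theorem~\ref{th:fib} and the Madsen--Weiss theorem, $\Theta\to\Pi$ is a rational
homology isomorphism in degrees $\le r$. Both spaces are simply connected, so this
map is rationally $r$-connected. The same is then true of $(\kappa,q)$.

The components of the space of maps from a finite complex to a simply connected
space are nilpotent, and their formation commutes with rationalization \cite{HMR}.
Since $\dim S=2$, the map
\begin{equation}\label{eq:split}
\Map_*^0(S,A)\longrightarrow\Map^0_*(S,\Pi)\times\Map^0_*(S,B)
\end{equation}
is rationally $(r-2)$-connected. It therefore induces an isomorphism in rational
cohomology in degrees $\le r-3=\lfloor(2g-13)/3\rfloor$.

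The first factor in \eqref{eq:split} is
\[
\prod_{2i\le r}K(\Q,2i-1)^{2h}\ \times\prod_{4\le2i\le r}K(\Q,2i-2).
\]
Its cohomology is freely generated by the slant products of the classes $\kappa_i$
with $\gamma_j$ and $[S]$. In degrees $\le r-3$ it agrees with $\Lambda$.

The second factor is $\Map^0_\partial(S^\circ,\Sigma^2\BO(2)_+)$. McDuff's theorem,
in its version with labels \cite{Mc,Bod}, says that for a compact connected
parallelized surface $U$ with nonempty boundary and a connected space $D$, scanning
is a homology equivalence $C_\infty(U;D)\to\Map^0_\partial(U,\Sigma^2D_+)$. Thus the
second factor has the cohomology of $C_\infty(S^\circ;\BO(2))$.

Finally, the rational dual of the colimit in Theorem~\ref{th:hp} is the inverse
limit of the cohomology groups. That isomorphism is induced by maps of spaces, so
it respects cup products. Together with the K\"unneth theorem this proves
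Theorem~\ref{th:main}.
\end{proof}

\begin{example}\label{ex:betti}
Let $S=S^2$. Rationally, $B$ is a wedge of spheres of dimensions $4j+2$ with
$j\ge0$. Hence $\pi_*(\Omega B)\otimes\Q$ is the free graded Lie algebra on classes
$x_j$ of degree $4j+1$. A basis element of degree $d\ge2$ contributes a free
generator of degree $d-1$ to $H^*(\Omega^2_0B;\Q)$. For $2\le d\le7$ the basis is
\[
[x_0,x_0],\qquad x_1,\qquad[x_0,x_1],\qquad[x_0,[x_0,x_1]],
\]
which gives generators of degrees $1,4,5,6$. The classes $\kappa_i/[S^2]$ give
generators of degrees $2,4,6,\dots$. For $g\ge16$ the stable Poincar\'e series
therefore begins with
\[
1+t+t^2+t^3+3t^4+4t^5+6t^6 .
\]
\end{example}

Theorem~\ref{th:fib} also controls torsion. Here is the first instance.

\begin{corollary}
Let $S=S^2$ and $g\ge8$. The stable abelianization $\colim_kH_1(\Br(f\#ku);\Z)$ is
the sum of $\Z$ and a finite group of order dividing $48$.
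\end{corollary}

\begin{proof}
By Theorem~\ref{th:hp} this group is $H_1(\Omega^2_0A)=\pi_3(A)$. We have
$B\simeq S^2\vee\Sigma^2\BO(2)$, and so $\pi_3(B)=\Z\oplus\Z/2$.

Since $r\ge4$, the maps from the plus construction $K^+$ to $\Theta$ and to
$\Omega_0^\infty\MTSO(2)$ are isomorphisms on $\pi_3$. Hence $\pi_3(\Theta)=\Z/24$
by \cite{Eb}. The exact sequence $\Z/24\to\pi_3(A)\to\Z\oplus\Z/2$ shows that
$\pi_3(A)$ is finitely generated, with torsion of order dividing $48$. Its rank is
one because $(\kappa,q)$ is rationally $r$-connected.
\end{proof}

\end{document}
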